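\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\cc{\curvearrowright}
\def\cP{{\mathcal P}}
\def\Z{{\mathbb Z}}

\begin{document}
\title{Isomorphisms of Bernoulli shifts over infinite groups\\ without Ornstein theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bowen showed that two Bernoulli shifts over a countably infinite group are isomorphic if their base spaces have equal Shannon entropy and neither is carried by two points. We give a short proof from first principles. It assumes no isomorphism theorem, not even for $\Z$.
\end{abstract}

\section{Introduction}

Given a countable group $G$ and a standard probability space $(K,\kappa)$, the \emph{Bernoulli shift} with base $(K,\kappa)$ is the action $G\cc (K^G,\kappa^G)$ defined by $(fx)(g)=x(f^{-1}g)$. Two such actions are \emph{isomorphic} if some isomorphism of the underlying measure spaces commutes with $G$. The \emph{Shannon entropy} of the base is
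$$H(K)=H(K,\kappa)=\int -\log_2\kappa(\{k\})\,d\kappa(k)\in[0,\infty].$$
In particular, it is infinite unless $\kappa$ is purely atomic.

Over $\Z$, this number is an isomorphism invariant by work of Kolmogorov \cite{Ko58} and a complete invariant by work of Ornstein \cite{Or70a,Or70b}. Following Stepin, one calls $G$ \emph{Ornstein} if bases of equal entropy always give isomorphic shifts over $G$. This property passes from a subgroup to the whole group \cite{St75} and holds for infinite amenable groups \cite{OW87}. Bowen \cite{Bo12} calls a space carried by at most two points a \emph{two-atom space}, and calls $G$ \emph{almost Ornstein} if it has the same property once these bases are excluded. Our purpose is to give a simple proof of his theorem.

\begin{thm}[Bowen]\label{thm:main}
Let $G$ be a countably infinite group. If $(K,\kappa)$ and $(L,\lambda)$ are standard probability spaces of equal entropy, finite or infinite, and neither is a two-atom space, then $G\cc(K^G,\kappa^G)$ and $G\cc(L^G,\lambda^G)$ are isomorphic.
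\end{thm}

Seward \cite{Se22} later removed the exception. The last section, which is not needed for Theorem \ref{thm:main}, recovers his result by the same method.

\begin{thm}[Seward]\label{thm:all}
Theorem \ref{thm:main} remains true when two-atom spaces are allowed.
\end{thm}

The earlier proofs are reductions to $\Z$. They find a common factor of the two shifts and use an aperiodic element of its full group to arrange coordinates in lines. The isomorphism along these lines then comes from a deep theorem: Thouvenot's relative isomorphism theorem \cite{Th75} in \cite{Bo12}, and Ornstein's theorem in \cite{Se22}. The related result on Bernoulli extensions in \cite[Theorem 3.1]{BHI18} also rests on Ornstein's theorem.

We keep the common factor, but use neither the lines nor these theorems. The only ergodic theory we quote is that a Bernoulli shift over an infinite group is mixing, so that its product with an ergodic action is ergodic. We show that, over a non-atomic ergodic action, independent labels of any kind are isomorphic to fair coins of the same total entropy. There are three steps.
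\begin{enumerate}
\item Labels can be moved between sets of sites of equal density. This turns the chain rule for Shannon entropy into an isomorphism.
\item By the chain rule, any labels become fair coins after we adjoin a remainder of arbitrarily small entropy.
\item Adjoin a remainder to the remainder, and so on. Bracketing the resulting infinite sum in two ways gives an exact isomorphism.
\end{enumerate}

Each ingredient has a history. Moving labels along a matching is Meshalkin's idea \cite{Me59}, and our matching is the classical exhaustion of Hopf and Dye (see \cite{Dy59}). Treating the chain rule as an algebraic relation goes back to Faddeev \cite{Fa56}. We use von Neumann's extraction of a fair coin \cite{vN51} and the Knuth--Yao simulation of a distribution by fair coins \cite{KY76}; such procedures have been used to construct factor maps, for example in \cite{HHPR07,Sp20}. The double bracketing is the Eilenberg--Mazur swindle. The passage through a third base space comes from \cite{KS79,Bo12}.

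The closest construction we know is that of Nicoara and Popa \cite[\S3]{NP26}. On the way to a finer theorem for $\Z$, they repeatedly extract fair bits and match them to positions prescribed by an odometer. They prove that the limiting map is invertible by random coding and Hamming-distance estimates. The point of the third step above is that no such approximation argument is needed.

\section{Preliminaries}

From now on $G$ is countably infinite, spaces are standard, actions preserve a probability measure, and null sets are discarded. ``Countable'' includes finite, and $0\cdot\infty=0$.

\subsection{Entropy}

A subset $C\subset K$ of positive measure is regarded as a probability space with the normalized measure. If $C$ is a union of cells of a countable partition $\cP$, then $C/\cP$ denotes the probability space of those cells. For every countable partition $\cP$ of $K$,
\begin{equation}\label{eq:H1}
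H(K)=H(K/\cP)+\sum_{C\in\cP}\kappa(C)H(C).
\end{equation}
Every number in $[0,\infty]$ is the entropy of some space. By \eqref{eq:H1}, we can therefore raise the entropy of a finite space to any larger value by subdividing one chosen atom. If that value is finite, finitely many pieces suffice.

A \emph{filtration} of $K$ is a sequence of countable partitions $\cP_0=\{K\},\cP_1,\cP_2,\dots$, each refining the one before, which together separate points. Every standard space has a filtration by finite partitions. Monotone convergence gives $H(K/\cP_n)\to H(K)$, and hence
\begin{equation}\label{eq:H2}
H(K)=\sum_{n\ge0}\sum_{C\in\cP_n}\kappa(C)H(C/\cP_{n+1}).
\end{equation}

\subsection{Bernoulli extensions}

Fix an ergodic action $G\cc(Z,\zeta)$ with $\zeta$ non-atomic. An \emph{extension} of $Z$ is an action together with a factor map onto $Z$. We write $X\cong Y$ if two extensions admit an isomorphism compatible with their maps to $Z$.

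The \emph{sum} $\sum_iX_i$ of countably many extensions is their relatively independent product over $Z$: choose $z$ with law $\zeta$, and then choose independently a point above $z$ in each $X_i$, according to its fiber measure. Sums, including infinite ones, can be reordered and regrouped freely, and $Z$ itself is a neutral element. Moreover, if $X_i\cong Y_i$ for all $i$, then $\sum_iX_i\cong\sum_iY_i$. Indeed, an isomorphism over $Z$ preserves almost every fiber measure, so we can apply the given isomorphisms coordinatewise.

A measurable set $A\subset Z$ determines sets of \emph{sites}
$$A(z)=\{g\in G:~g^{-1}z\in A\},$$
which satisfy $A(fz)=fA(z)$. Let $[A,K]$ be the extension obtained by placing independent labels of law $\kappa$ at these sites. Its points are the pairs $(z,x)$ with $x\in K^{A(z)}$, its fiber measures are $\kappa^{A(z)}$, and $f(z,x)=(fz,fx)$. It is a factor of $Z\times K^G$, so it is ergodic.

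\begin{lem}\label{lem:move}
If $\zeta(A)=\zeta(B)$, then $[A,K]\cong[B,K]$.
\end{lem}

\begin{proof}
Enumerate $G=\{g_1,g_2,\dots\}$ and define inductively
$$A_n=\Big(A\setminus\bigcup_{i<n}A_i\Big)\cap g_n^{-1}\Big(B\setminus\bigcup_{i<n}g_iA_i\Big).$$
The leftover sets $A'=A\setminus\bigcup_nA_n$ and $B'=B\setminus\bigcup_ng_nA_n$ have equal measure, and no translate of $A'$ meets $B'$. By ergodicity both are null. So for a.e.\ $z$,
$$A(z)=\bigsqcup_nA_n(z),\qquad B(z)=\bigsqcup_nA_n(z)g_n^{-1}.$$
Move the label at each site $g\in A_n(z)$ to the site $gg_n^{-1}$. For fixed $z$ this is a bijective reindexing, which carries $\kappa^{A(z)}$ to $\kappa^{B(z)}$. It is equivariant because left and right multiplication commute.
\end{proof}

\subsection{Formal sums}

For $t\in[0,1]$, let $t[K]$ denote $[A,K]$, where $A$ is any set of measure $t$. By Lemma \ref{lem:move}, this is well defined up to isomorphism. Partitioning $A$ shows that $t[K]\cong\sum_it_i[K]$ whenever $t=\sum_it_i$. For $t\in(1,\infty]$ we take this formula, with all $t_i\le1$, as the definition. The choice of the $t_i$ does not matter, since any two countable partitions of $[0,t)$ into intervals have a common refinement.

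A \emph{formal sum} is an expression $a=\sum_it_i[K_i]$ with countably many terms. It determines an extension of $Z$ and a number
$$h(a)=\sum_it_iH(K_i)\in[0,\infty].$$
We write $a\sim b$ if the two extensions are isomorphic \emph{and} $h(a)=h(b)$. (Thus we never need to know whether $h$ is an isomorphism invariant.) This equivalence relation respects countable sums, and
\begin{equation}\label{eq:rules}
\sum_it_i[K]\sim\Big(\sum_it_i\Big)[K],\qquad\qquad t[K]\sim\frac tn[K^n].
\end{equation}
The second rule follows from the first, because a label from $K^n$ is $n$ independent labels from $K$. Finally, $s\beta$ stands for $s[K]$ with $K$ a fair coin, so that $h(s\beta)=s$.

\section{Almost Ornstein groups}

\begin{lem}[Chain rule]\label{lem:chain}
For every filtration $(\cP_n)$ of $(K,\kappa)$ and every $t\in[0,\infty]$,
$$t[K]\sim\sum_{n\ge0}\sum_{C\in\cP_n}t\kappa(C)[C/\cP_{n+1}].$$
In particular, if $\cP$ is a partition of a countable space $K$, then
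\begin{equation}\label{eq:chain}
t[K]\sim t[K/\cP]+\sum_{C\in\cP}t\kappa(C)[C].
\end{equation}
\end{lem}

\begin{proof}
The values of $h$ agree by \eqref{eq:H2}. By \eqref{eq:rules} we may assume $t\le1$. Choose $A\subset Z$ of measure $t$ and, for each cell $C$, a set $B_C\subset Z$ of measure $t\kappa(C)$. Put
$$X_n=[A,K/\cP_n],\qquad E_n=\sum_{C\in\cP_n}[B_C,C/\cP_{n+1}].$$
Coarsening the labels gives factor maps $X_{n+1}\to X_n$, and $X_0=Z$.

For $C\in\cP_n$, let $A_C=\{(z,x)\in X_n:~z\in A,~x(e)=C\}$. This set has measure $t\kappa(C)$, and the sites it determines are those labelled $C$. To pass from $X_n$ to $X_{n+1}$ is to choose independently, at each site labelled $C$, an element of $C/\cP_{n+1}$. In other words, as an extension of $X_n$,
$$X_{n+1}\cong\sum_{C\in\cP_n}[A_C,C/\cP_{n+1}],$$
where the right side is formed with $X_n$ in place of $Z$.

Since $X_n$ is ergodic, Lemma \ref{lem:move} applies over $X_n$ and lets us replace each $A_C$ by the preimage of $B_C$. The positions of the new labels then depend on $z$ alone. This gives an isomorphism $X_{n+1}\cong X_n+E_n$ over $Z$ whose first coordinate is the factor map $X_{n+1}\to X_n$.

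By induction we obtain isomorphisms $X_n\cong E_0+\dots+E_{n-1}$ which commute with the projections from level $n+1$ to level $n$. They identify the inverse limits. The limit on the right is $\sum_nE_n$, and the limit on the left is $[A,K]$ because the partitions separate points.

For \eqref{eq:chain}, take $\cP_1=\cP$ and let $\cP_n$ be the partition into points for $n\ge2$.
\end{proof}

\begin{lem}\label{lem:coins}
Let $a$ be a formal sum.
\begin{enumerate}
\item[(i)] If $h(a)>0$, then $a\sim r+\delta\beta$ for some formal sum $r$ and some $0<\delta<\infty$.
\item[(ii)] For every $\epsilon>0$, there are a formal sum $r$ with $h(r)\le\epsilon$ and an $s\in[0,\infty]$ such that $a+r\sim s\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:chain} and \eqref{eq:rules}, we may assume that each term $t[K]$ of $a$ has $K$ finite and $t\le1$. It then suffices to treat a single term: in (i) take any term with $tH(K)>0$, and in (ii) use $2^{-i}\epsilon$ for the $i$-th term and add the results.

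(i) Choose distinct points $k,l\in K$ of positive mass. Let $\cP$ be the partition of $K^2$ whose only cell with more than one point is $\{(k,l),(l,k)\}$. That cell is a fair coin, so \eqref{eq:rules} and \eqref{eq:chain} give
$$t[K]\sim\tfrac t2[K^2]\sim\tfrac t2[K^2/\cP]+t\kappa(k)\kappa(l)\beta.$$

(ii) Replacing $t[K]$ by $\frac tn[K^n]$, we may assume $4t\le\epsilon$. Expand each mass $\kappa(k)$ in binary, and split $k$ into a set $D_k$ of points whose masses are the distinct powers of $2$ in that expansion. Let $D=\bigsqcup_kD_k$. The normalized masses $p_1>p_2>\cdots$ of $D_k$ satisfy $p_i\le2^{1-i}$. Gibbs' inequality, applied with the weights $2^{-i}$, gives $H(D_k)\le\sum_iip_i\le4$. So by \eqref{eq:chain},
$$t[D]\sim t[K]+r,\qquad\text{where }r=\sum_kt\kappa(k)[D_k]\text{ and }h(r)\le4t\le\epsilon.$$

Now lay the points of $D$ end to end in $[0,1)$, in order of non-increasing mass, as half-open intervals with those masses as lengths. Each is a dyadic interval, since its left endpoint is a multiple of its length. Starting from $\cP_0=\{[0,1)\}$, obtain $\cP_{n+1}$ by halving every interval of $\cP_n$ that is not already a point of $D$. This is a filtration of $D$ in which each $C/\cP_{n+1}$, for $C\in\cP_n$, is a fair coin or a single point. By Lemma \ref{lem:chain}, $t[D]\sim s\beta$ for some $s$.
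\end{proof}

\begin{prop}\label{prop:key}
Every formal sum $a$ satisfies $a\sim h(a)\beta$.
\end{prop}

\begin{proof}
If $h(a)=0$, both extensions are $Z$. Otherwise write $a\sim r_0+\delta\beta$ as in Lemma \ref{lem:coins}(i). Applying Lemma \ref{lem:coins}(ii) repeatedly, choose formal sums $r_1,r_2,\dots$ with
$$h(r_n)\le2^{-n}\delta,\qquad r_{n-1}+r_n\sim s_n\beta\qquad(n\ge1).$$
Let $R=r_1+r_2+\cdots$. Grouping the terms in two ways gives
\begin{align*}
R&=(r_1+r_2)+(r_3+r_4)+\cdots\sim\sigma\beta,& \sigma&=s_2+s_4+\cdots,\\
r_0+R&=(r_0+r_1)+(r_2+r_3)+\cdots\sim\sigma'\beta,& \sigma'&=s_1+s_3+\cdots.
\end{align*}
Here $\sigma=h(R)\le\delta$, so $\delta\beta\sim R+(\delta-\sigma)\beta$. Therefore
$$a\sim r_0+R+(\delta-\sigma)\beta\sim(\sigma'+\delta-\sigma)\beta.$$
The last coefficient equals $h(a)$, because $\sim$ preserves $h$.
\end{proof}

\begin{cor}\label{cor:common}
Suppose $H(K)=H(L)$ and there are sets $E\subset K$ and $F\subset L$ with $0<\kappa(E)=\lambda(F)<1$. Then the Bernoulli shifts $K^G$ and $L^G$ are isomorphic.
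\end{cor}

\begin{proof}
Let $p=\kappa(E)$, and take for $Z$ the Bernoulli shift with base $(p,1-p)$. It is ergodic and non-atomic since $G$ is infinite. Recording which coordinates lie in $E$ presents $K^G$ as the extension $p[E]+(1-p)[K\setminus E]$ of $Z$. Likewise, $L^G$ is $p[F]+(1-p)[L\setminus F]$. By \eqref{eq:H1}, both formal sums have $h=H(K)-H(p,1-p)$. Now apply Proposition \ref{prop:key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Neither base is a two-atom space, so each can be partitioned into three sets of positive measure. Let the measures be $p_1\ge p_2\ge p_3$ for $K$ and $q_1\ge q_2\ge q_3$ for $L$. By symmetry, assume $q_3\le p_3$. Moving mass from a smaller atom to a larger one cannot increase entropy, so
$$H(p_1,\;p_2+p_3-q_3,\;q_3)\le H(p_1,p_2,p_3)\le H(K).$$
Subdivide the middle atom on the left to obtain a space $N$ with $H(N)=H(K)=H(L)$. It has a set of measure $p_1$ and a set of measure $q_3$. By Corollary \ref{cor:common}, $N^G$ is isomorphic both to $K^G$ and to $L^G$.
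\end{proof}

\section{Ornstein groups}

To include two-atom spaces we need only a different common factor. We use the markers of Seward \cite{Se22} on a finite subgroup, and those of Keane and Smorodinsky \cite{KS79} on an infinite cyclic one. The next lemma is a variant of \cite[Lemma 2.5]{Se22}, which corresponds to $n\ge5$. Allowing $n\ge3$ removes the need for the Burnside-type results used there.

\begin{lem}\label{lem:marker}
Let $K=\{0,1\}$ with $0<\kappa(0)\le1/2$, and let $n\ge3$. There is a finite space $(L,\lambda)$ with at least three atoms, among them $0$ and $1$, such that $H(L)=H(K)$ and $\lambda(0)^{n-1}\lambda(1)=\kappa(0)^{n-1}\kappa(1)$.
\end{lem}

\begin{proof}
Put $p=\kappa(0)$, $f(r)=r^{n-1}(1-r)$ and $u=f(p)$. The set $I=\{r\in(1-p,1):~f(r)>u\}$ is nonempty, because $f(1-p)>u$ if $p<1/2$, and $f'(1/2)>0$. Its supremum $\rho$ satisfies $f(\rho)=u$ and $\rho>1-p$. For $r\in I$, the probability vector
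$$\big(r,\;u/r^{n-1},\;1-r-u/r^{n-1}\big)$$
has positive entries. As $r\to\rho$, its entropy tends to $H(\rho,1-\rho)<H(K)$. Fix $r\in I$ for which the entropy is less than $H(K)$, name the first two atoms $0$ and $1$, and subdivide the third.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The group $G$ has a subgroup $C$ which is either infinite cyclic or finite of order at least $3$. Indeed, if no cyclic subgroup qualifies, then $G$ is abelian of exponent $2$ and has a subgroup of order $4$. Put $n=|C|$ if $C$ is finite, and $n=3$ otherwise.

The case of zero entropy is trivial. By Theorem \ref{thm:main}, it therefore suffices to show that $K^G$ and $L^G$ are isomorphic for $K,L$ as in Lemma \ref{lem:marker}. Let $u=\lambda(0)^{n-1}\lambda(1)$. We will define a nontrivial factor $x\mapsto z\in\{0,1\}^G$ of $L^G$ whose law $\zeta$ depends on $L$ only through $u$. Being mixing and nontrivial, this factor is ergodic and non-atomic. We will then present $L^G$ over it as a formal sum for which $h$ depends on $L$ only through $u$ and $H(L)$. The same construction applies to $K$, so Proposition \ref{prop:key} will finish the proof.

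\medskip
\emph{Case 1: $C$ is finite.} Call a coset $gC$ \emph{marked} if $x$ equals $1$ at one of its points and $0$ at all the others. Let $z=x$ on marked cosets and $z=0$ elsewhere. The restrictions of $z$ to the cosets are independent, and each of the $n$ possible nonzero patterns has probability $u$. So $u$ determines $\zeta$.

The action of $C$ on this factor is essentially free. To see this, fix $c\in C\setminus\{e\}$. For each $g$, the event $\{z(g)=1,\ z(cg)=0\}$ has probability at least $u(1-u)$ and involves only the cosets $gC$ and $cgC$. We can choose infinitely many of these events that involve disjoint sets of cosets. Almost surely one of them occurs, and then $cz\ne z$.

Let $A$ consist of the least point, in some Borel linear order, of each $C$-orbit in $\{z:~z|_C=0\}$. By freeness, $\zeta(A)=(1-nu)/n$, and $A(z)$ consists of exactly one site from each unmarked coset. Record the word $(x(gc))_{c\in C}$ at each $g\in A(z)$. This identifies $L^G$ with $[A,U]$, where $U\subset L^C$ is the set of unmarked words. By \eqref{eq:H1},
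$$h=\frac{1-nu}{n}H(U)=H(L)-\frac1nH(u,\dots,u,1-nu).$$

\medskip
\emph{Case 2: $C=\langle c\rangle$ is infinite.} Let $z(g)=1$ exactly when $(x(gc^{-2}),x(gc^{-1}),x(g))=(0,0,1)$. Two occurrences of $001$ cannot overlap. Hence the probability that $z=1$ throughout a finite set $F$ is $u^{|F|}$ if the corresponding triples of sites are disjoint, and $0$ otherwise. Again $u$ determines $\zeta$.

Let $W$ be the random word obtained by reading independent letters of law $\lambda$ until $001$ first appears, and let $\tau$ be its length. Let $W_m\subset L^m$ be the set of possible values of $W$ of length $m$. Cutting after each site with $z=1$ divides every coset of $C$ into words. Since occurrences do not overlap, prescribing the cuts between two given cuts imposes only that each intervening word lie in the appropriate $W_m$. So, given $z$, the words are independent, and a word of length $m$ has the normalized law of $W_m$.

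Let $A_m$ be the set of $z$ for which $z(e)=1$ and the next $1$ along $C$ is at $c^m$. Then $\zeta(A_m)=u\,\mathbb P(\tau=m)$, so $u$ determines the law of $\tau$. Recording each word at the site just before it identifies $L^G$ with $\sum_m[A_m,W_m]$. The stopping time $\tau$ has an exponential tail, so its mean and entropy are finite. Wald's identity gives
$$H(W)=\mathbb E\sum_{i=1}^{\tau}-\log_2\lambda(W(i))=\mathbb E[\tau]\,H(L).$$
By \eqref{eq:H1} we conclude that
$$h=u\sum_m\mathbb P(\tau=m)H(W_m)=u\big(\mathbb E[\tau]\,H(L)-H(\tau)\big),$$
which depends only on $u$ and $H(L)$.
\end{proof}

\end{document}
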